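\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bsum}{\boxplus_\beta}
\newcommand{\bprod}{\boxtimes_\beta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Positive eigenvalue laws for $\beta$-sums and $\beta$-products of random matrices}
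\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The product formulas for multivariate Bessel and Heckman-Opdam functions extend the sum and product of invariant random matrices to all $\beta > 0$, and the results are conjectured to be probability measures. We prove that each individual eigenvalue of a $\beta$-sum or $\beta$-product has a nonnegative law, for all $\beta$, all sizes, and all spectra. The proof realizes the eigenvalue counting function as the number of negative pivots in a Markov chain modeled on Gaussian elimination. With this model we prove rigidity and a central limit theorem for bulk eigenvalues of $\beta$-sums. Positivity of the joint law remains open.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The aim of this paper is to give a probabilistic meaning, at every $\beta > 0$, to the eigenvalues of a sum or product of two invariant random matrices. For $\beta = 1, 2, 4$, the spectrum of $A + UBU^*$ with $U$ Haar distributed is encoded by the product formula for multivariate Bessel functions. The spectrum of $AUBU^*$ is encoded in the same way by Heckman-Opdam hypergeometric functions. Both formulas make sense for all $\beta > 0$ and define the $\beta$-sum and $\beta$-product of two spectra, but only as possibly signed objects. It is conjectured in \cite{Ros, RV, GM} that they are probability measures. We prove that all of their one-eigenvalue marginals are probability measures, and we find the fluctuations of these marginals in the bulk. We do not prove the full conjecture, as our method says nothing about the joint law of two eigenvalues.

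Our starting point is the work of Sun in \cite{Sun}, which realizes multivariate Bessel ensembles and the principally specialized Heckman-Opdam ensembles of \cite{BG} by Wishart and Jacobi matrices at $\beta = 1, 2$. These ensembles exist for all $\beta$, and their matrix models are assembled from rank one updates, for which a general $\beta$ substitute is known \cite{FR}. No substitute has been available for operations of full rank. We construct one which is exact for the number of eigenvalues below a point and for the determinant at that point.

We now state the results and compare them with earlier work. The definitions are repeated in more detail in the body of the paper.

\subsection{Results on positivity}

Let $\BB(a; y)$ be the multivariate Bessel function of $a, y \in \CC^N$ with parameter $\beta$, and let $C_\lambda$ be the Jack polynomials with parameter $\theta = \beta/2$. For $a, b \in \RR^N$, with positive entries in the case of the product, the $\beta$-sum and $\beta$-product are the linear functionals on symmetric polynomials in $c = (c_1, \ldots, c_N)$ defined by
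\begin{equation} \label{eq:def}
\EE_{a \bsum b}[\BB(c; y)] = \BB(a; y) \BB(b; y), \qquad \EE_{a \bprod b}[C_\lambda(c)] = \frac{C_\lambda(a) C_\lambda(b)}{C_\lambda(1^N)}.
\end{equation}
We write $a * b$ for either one. We allow $a$ to be random with compactly supported law, in which case we also average over $a$. A finite, compactly supported signed measure $M$ on $\WW = \{c_1 \leq \cdots \leq c_N\}$ \textit{represents} $a * b$ if it gives the same functional. Such an $M$ exists whenever $a$ has a smooth density supported in the interior of $\WW$ (Lemma \ref{lem:smooth}). The measures in the next theorem are therefore uniquely determined, and they are the laws of the individual eigenvalues of $a * b$.

{\renewcommand{\thetheorem}{\ref{thm:pos}}
\begin{theorem}
For all $\beta > 0$, $N \geq 1$, and $a, b$, there are compactly supported probability measures $\rho_1^{a * b}, \ldots, \rho_N^{a * b}$ on $\RR$, weakly continuous in $a$ and stochastically increasing in each entry of $a$ and $b$, with the following property. If $a$ is deterministic or random and $M$ represents $a * b$, then the image of $M$ under $c \mapsto c_j$ is $\EE\, \rho_j^{a * b}$.
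\end{theorem}
\addtocounter{theorem}{-1}}

{\renewcommand{\thetheorem}{\ref{corr:dos}}
\begin{corr}
For all deterministic $a, b$ and every polynomial $f$, we have
\[
\EE_{a * b}\Big[\sum_{i = 1}^N f(c_i)\Big] = \sum_{j = 1}^N \int f \, d\rho_j^{a * b}.
\]
In particular, the density of states of $a * b$ is a probability measure.
\end{corr}
\addtocounter{theorem}{-1}}

The measures $\rho_j^{a * b}$ are explicit. Starting from the list $u = a$, we perform $N$ steps. Each step uses one number $v_k$ and fresh Dirichlet weights $w_i$, records the \textit{pivot} $\sum_i w_i (u_i - v_k)$, and replaces $u$ by the roots in $y$ of $\sum_i w_i (u_i - v_k) \prod_{l \neq i} (u_l - y)$. Take $v_k = x - b_k$ for the sum and $v_k = x/b_k$ for the product. Theorem \ref{thm:model} shows that the number of negative pivots is distributed as the number of eigenvalues below $x$.

\subsection{Results on fluctuations}

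Let $\HH$ be the upper half-plane, let $m_\mu(z) = \int (y - z)^{-1} d\mu(y)$, and let $\boxplus$ denote free convolution. We call $E \in \RR$ a \textit{bulk point} of $\mu \boxplus \nu$ if there are $\omega_1, \omega_2 \in \HH$ with
\[
m_\mu(\omega_1) = m_\nu(\omega_2) = (E - \omega_1 - \omega_2)^{-1}.
\]
Let $a, b$ depend on $N$, and suppose that their empirical measures $\mu_N, \nu_N$ converge weakly to probability measures $\mu, \nu$, at least one of which has more than two points in its support. Let $F_N$ and $F$ be the distribution functions of $\mu_N \boxplus \nu_N$ and $\mu \boxplus \nu$. No further regularity of $a$ and $b$ is assumed.

{\renewcommand{\thetheorem}{\ref{thm:clt}}
\begin{theorem}
Let $\beta > 0$, let $E$ be a bulk point, and let $j/N \to F(E)$. Define $x_j$ by $F_N(x_j) = j/N$, and let $X_j$ have law $\rho_j^{a \bsum b}$. Then
\[
\pi F'(E) N \sqrt{\frac{\beta}{\log N}}\, (X_j - x_j)
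\]
converges in law to a standard Gaussian. Moreover, $\PP(|X_j - x_j| > N^{\eps - 1}) \leq N^{-D}$ for all $\eps, D > 0$ and large $N$.
\end{theorem}
\addtocounter{theorem}{-1}}

For $\beta = 1, 2, 4$, the variable $X_j$ is the $j$-th eigenvalue of $A + UBU^*$. We are not aware of an earlier proof of the central limit theorem even in these cases.

\subsection{Relation to the literature}

Positivity of the product formulas was conjectured in Dunkl theory and Heckman-Opdam theory; see \cite{Ros, RV}. Gorin-Marcus formulated the question for random matrices in \cite{GM} and related it to Stanley's conjecture \cite{Sta} on the structure constants of Jack polynomials, for which see \cite{Mic} for recent work. Positivity is known for $\beta = 1, 2, 4$, for $N = 2$, and when one summand has rank one or is a Gaussian or Laguerre ensemble. The closest result we know for general $\beta$, $N$, $a$, and $b$ is the radial product formula of R\"osler in \cite{Ros}, which shows that $\sum_i c_i^2$ has a nonnegative law under the $\beta$-sum. Asymptotic work on $\beta$-sums has either used moments, as in \cite{GM, BCG}, or taken summands for which positivity is known, as in \cite{KX, PX}.

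For $\beta = 1, 2$, optimal local laws and rigidity for $A + UBU^*$ are due to Bao-Erd\H{o}s-Schnelli in \cite{BES1, BES2}. Bulk universality was proved in \cite{CL}, and a mesoscopic central limit theorem in \cite{BSX}. Gaussian fluctuations of a single eigenvalue were found for the GUE by Gustavsson in \cite{Gus}; see \cite{BMP} for $\beta$-ensembles.

Several ingredients of our proof have known counterparts. With equal weights, our chain is the iterated polar derivative used to deduce Grace's theorem from Laguerre's \cite{RS}, and Grace's theorem underlies the real-rootedness of finite free convolution \cite{MSS}. The recursion in Proposition \ref{prop:moments} is a rational analogue of the integral recursion for the interpolation kernel of Rains in \cite{Rai}. Writing a characteristic polynomial as a product of random factors recalls \cite{BHNY}, and Section \ref{sec:fluct} follows a single characteristic in the spirit of \cite{HL}.

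\subsection{Outline of method and organization}

Section \ref{sec:bessel} collects facts on Jack polynomials and Bessel functions and expresses the moments of $\det(c - x)$, for $x$ far below the spectrum, through one kernel. In Section \ref{sec:chain}, we show that the chain has the same moments, continue this identity through the lower half-plane to all real $x$, and recover the counting function from the boundary values. A monotone coupling then gives positivity. In Section \ref{sec:fluct}, we analyze the chain for large $N$ in a coordinate built from the subordination functions. Appendix \ref{sec:elem} contains three elementary lemmas.

\section{Multivariate Bessel functions and the operations $\bsum$ and $\bprod$} \label{sec:bessel}

In this section, we recall the special function identities that we need, define the two operations, and compute the moments of their characteristic polynomials.

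\subsection{Notations}

Fix $\beta > 0$ and set $\theta = \beta/2$. For $x \in \CC^N$, write
\[
\tr x = \sum_i x_i, \qquad \det(x)^s = \prod_i x_i^s, \qquad \|x\| = \max_i |x_i|,
\]
using principal branches. Inverses, inequalities, and the addition of a scalar are taken entrywise. A \textit{Dirichlet vector} is a random point of a simplex with the Dirichlet law of parameters $(\theta, \ldots, \theta)$. The number of negative eigenvalues of a real symmetric matrix $S$ is denoted $n_-(S)$.

\subsection{Jack polynomials}

We refer to \cite{Sta} and \cite[Chapters 12 and 13]{For} for this material. The Jack polynomials $C_\lambda$ with $\ell(\lambda) \leq N$ form a homogeneous basis of the symmetric polynomials, normalized by $\sum_{|\lambda| = n} C_\lambda(x) = (\tr x)^n$. They have nonnegative coefficients. Setting $x_N = 0$ gives the Jack polynomial in $N - 1$ variables if $\ell(\lambda) < N$, and gives $0$ otherwise. With $[r]_\lambda = \prod_i (r - \theta(i - 1))_{\lambda_i}$, we have
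\begin{equation} \label{eq:binom}
\det(1 - x)^s = \sum_\lambda \frac{[-s]_\lambda}{|\lambda|!} C_\lambda(x) \qquad \text{for } \|x\| < 1.
\end{equation}
The following statement is the integral formula of Okounkov-Olshanski, combined with the Dixon-Anderson description of its density.

\begin{prop}[{\cite{OO}, \cite[Chapter 4]{For}}] \label{prop:corner}
Let $x \in \RR^N$, let $w$ be a Dirichlet vector, and let $x'$ be the list of roots of $\sum_i w_i \prod_{l \neq i} (y - x_l)$. If $\ell(\lambda) \leq N - 1$, then
\[
\frac{\EE\, C_\lambda(x')}{C_\lambda(1^{N - 1})} = \frac{C_\lambda(x)}{C_\lambda(1^N)}.
\]
\end{prop}

\subsection{Definition of the multivariate Bessel function}

The multivariate Bessel function, denoted $\BB^{N, N}_\beta$ in \cite{Sun}, is the entire function
\[
\BB(a; y) = \sum_\lambda \frac{C_\lambda(a) C_\lambda(y)}{|\lambda|!\, C_\lambda(1^N)}.
\]
It satisfies $\BB(a + t; y) = e^{t \tr y} \BB(a; y)$ for scalar $t$. Together with the positivity of the coefficients of $C_\lambda$, this gives
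\begin{equation} \label{eq:bound}
0 < \BB(a; y) \leq e^{(\max a) \tr y} \qquad \text{for } a \in \RR^N,\ y \geq 0.
\end{equation}
For $s < -\theta(N - 1)$, let $\varpi_s$ be the measure on $(0, \infty)^N$ with density proportional to
\[
\det(y)^{-s - \theta(N - 1) - 1} \prod_{i < j} |y_i - y_j|^{2\theta},
\]
normalized so that $\int e^{-\tr y} d\varpi_s = 1$. We will use Macdonald's Laplace transform identity.

\begin{prop}[\cite{BF, BR}] \label{prop:laplace}
For $s < -\theta(N - 1)$ and $u \in (0, \infty)^N$, we have
\[
\int \BB(-u; y)\, C_\lambda(y)\, d\varpi_s(y) = [-s]_\lambda\, C_\lambda(u^{-1}) \det(u)^s.
\]
\end{prop}

\subsection{Definition of the $\beta$-sum and $\beta$-product}

The functionals $\EE_{a \bsum b}$ and $\EE_{a \bprod b}$ are defined by (\ref{eq:def}), where the first identity is read as one of power series in $y$. Their values are symmetric polynomials in $a$ and in $b$. The list $b$ is always deterministic. The list $a$ may be random with compactly supported law. For the product, both lists take values in $(0, \infty)^N$.

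A finite real signed measure $M$ on $\WW$ with compact support \textit{represents} $a * b$ if $\int f\, dM = \EE_{a * b}[f]$ for all symmetric polynomials $f$. By the Stone-Weierstrass theorem, there is at most one such $M$. For $\beta = 1, 2, 4$, it is the law of the ordered eigenvalues of the matrix sum or product \cite{GM}.

\begin{lemma} \label{lem:smooth}
If $a$ has a smooth density with compact support in the interior of $\WW$, then $a * b$ is represented by a signed measure.
\end{lemma}
\begin{proof}
By the Paley-Wiener theorem for the Dunkl transform \cite{dJ}, the map
\[
g \mapsto \int g(c)\, \BB(c; iy) \prod_{k < l} |c_k - c_l|^{\beta} dc
\]
is a bijection from symmetric functions in $C_c^\infty(\RR^N)$ onto symmetric entire functions of $y$ which have exponential type and decrease rapidly on $\RR^N$. The function $\EE\, \BB(a; iy)$ is in this class. So is its product with $\BB(b; iy)$, since $\BB(b; iy)$ has exponential type and is bounded on $\RR^N$. The preimage of the product gives the density of $M$. For $a \bprod b$, we argue in the same way in logarithmic coordinates, using the Paley-Wiener theorem of \cite{Opd} and the fact that $C_\lambda(e^x)/C_\lambda(1^N)$ is a Heckman-Opdam hypergeometric function of $x$.
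\end{proof}

\subsection{Moments of the characteristic polynomial}

For $s < -\theta(N - 1)$ and $u, v \in \RR^N$ with $\min u > \max v$, define
\[
K_s(u, v) = \int \BB(-u; y)\, \BB(v; y)\, d\varpi_s(y).
\]
The integral converges by (\ref{eq:bound}). It is symmetric in the entries of $u$ and of $v$, and
\[
K_s(u + t, v + t) = K_s(u, v) = K_s(-v, -u).
\]
The function $t \mapsto K_s(u + t, v)$ extends holomorphically to $\Re t > \max v - \min u$. If $\|v\| < \min u$, we may expand $\BB(v; y)$ and apply Proposition \ref{prop:laplace} term by term, since the series is dominated by $e^{\|v\| \tr y}$. This gives
\begin{equation} \label{eq:series}
K_s(u, v) = \det(u)^s \sum_\lambda \frac{[-s]_\lambda}{|\lambda|!} \frac{C_\lambda(v) C_\lambda(u^{-1})}{C_\lambda(1^N)}.
\end{equation}
To treat both operations together, we set
\begin{equation} \label{eq:vd}
v(x) = x - b, \quad d = 1 \quad \text{for } \bsum; \qquad\qquad v(x) = x b^{-1}, \quad d = \det b \quad \text{for } \bprod.
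\end{equation}

\begin{lemma} \label{lem:link}
If $M$ represents $a * b$ and $s < -\theta(N - 1)$, then for all $x$ below a threshold independent of $s$,
\[
\int \det(c - x)^s dM(c) = d^s\, \EE\, K_s(a, v(x)).
\]
\end{lemma}
\begin{proof}
For the sum, Proposition \ref{prop:laplace} with $\lambda = \emptyset$ gives $\det(c - x)^s = \int e^{x \tr y} \BB(-c; y)\, d\varpi_s(y)$. Integrating against $M$ replaces $\BB(-c; y)$ by $\EE\, \BB(-a; y) \BB(-b; y)$, and $e^{x \tr y} \BB(-b; y) = \BB(x - b; y)$. For the product, (\ref{eq:binom}) and (\ref{eq:def}) show that the left side is
\[
(-x)^{Ns}\, \EE \sum_\lambda \frac{[-s]_\lambda}{|\lambda|!} \frac{C_\lambda(a) C_\lambda(b/x)}{C_\lambda(1^N)}.
\]
By (\ref{eq:series}), this equals $\det(b)^s\, \EE\, K_s(-x b^{-1}, -a) = d^s\, \EE\, K_s(a, v(x))$.
\end{proof}

\section{The elimination chain and positivity} \label{sec:chain}

We now define the chain, prove that it computes the counting function of $a * b$, and deduce Theorem \ref{thm:pos}.

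\subsection{Definition of the elimination chain}

Let $u \in \CC^k$, let $v \in \CC$, and let $w$ be a Dirichlet vector of length $k$. The \textit{step with pole $v$} produces the pivot $p = \sum_i w_i (u_i - v)$ and, if $p \neq 0$, the list $u' \in \CC^{k - 1}$ defined up to order by
\begin{equation} \label{eq:step}
\sum_{i = 1}^k w_i (u_i - v) \prod_{l \neq i} (u_l - y) = p \prod_{i = 1}^{k - 1} (u_i' - y).
\end{equation}
Since $w$ is exchangeable, the law of $(p, u')$ does not depend on the order of $u$. If $v$ is not an entry of $u$, the substitution $\eta = (y - v)^{-1}$ shows that
\begin{equation} \label{eq:mobius}
\text{the numbers } (u_i' - v)^{-1} \text{ are the roots of } \sum_i w_i \prod_{l \neq i} \big(\eta - (u_l - v)^{-1}\big).
\end{equation}

The \textit{elimination chain} with data $(u, v) \in \CC^N \times \CC^N$ starts from $u^N = u$. For $k = N, \ldots, 1$, it applies the step with pole $v_k$ to $u^k$, using an independent Dirichlet vector, to obtain $p_k$ and $u^{k - 1}$. We call the data \textit{generic} if $u_i \neq v_j$ for all $i, j$. For real generic data, we set
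\[
\Pi = \prod_{k = 1}^N p_k, \qquad \NN = \NN(u, v) = \#\{k : p_k < 0\}.
\]

\begin{remark}
For $\beta = 1, 2, 4$, the $p_k$ are the pivots of Gaussian elimination applied to $U - \diag(v)$, where $U$ is an invariant matrix with spectrum $u$. Sylvester's law of inertia then identifies $\NN$ with the number of negative eigenvalues. Our task is to reach the same conclusion without a matrix.
\end{remark}

\subsection{Real data}

For real data, define $n_k = \#\{l > k : p_l < 0\}$ and
\[
\Lambda_k(y) = n_k + \#\{i : u_i^k < y\},
\]
so that $\Lambda_0$ is the constant $\NN$.

\begin{lemma} \label{lem:real}
For real generic data, almost surely all pivots are nonzero and each pair $(u^k, (v_1, \ldots, v_k))$ is real and generic. If $w$ is the Dirichlet vector of step $k$ and $e = (\sqrt{w_i})_i$, then
\begin{equation} \label{eq:inertia}
\Lambda_{k - 1}(y) = n_k + n_-\big(\diag(u^k) - y + (y - v_k) e e^T\big).
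\end{equation}
In particular, $|\Lambda_{k - 1} - \Lambda_k| \leq 1$, and $\Lambda_{k - 1} = \Lambda_k$ near $v_k$. Finally, $|\Pi|$ is bounded in terms of $N$, $\|u\|$, and $\|v\|$.
\end{lemma}
\begin{proof}
The pivot and the value of (\ref{eq:step}) at $y = v_j$ are nonzero linear forms in $w$, so they are almost surely nonzero. The matrix in (\ref{eq:inertia}) has determinant equal to the left side of (\ref{eq:step}). Its diagonal entry in the direction $e$ is $p_k$, and its Schur complement on $e^\perp$ has the form $S - y$ with $S$ real symmetric and independent of $y$. Hence $u^{k - 1}$ is the spectrum of $S$, and (\ref{eq:inertia}) is the additivity of inertia under Schur complements. The matrix is a rank one perturbation of $\diag(u^k) - y$, and at $y = v_k$ it is the invertible matrix $\diag(u^k) - v_k$. This gives the next two claims.

The Mahler measure of a polynomial of degree less than $k$ lies between $2^{-k}$ and $1$ times the sum of the absolute values of its coefficients. Applying this to (\ref{eq:step}) gives
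\[
|p_k| \prod_i \max\{1, |u_i^{k - 1}|\} \leq 2^k (1 + |v_k|) \prod_i \max\{1, |u_i^k|\},
\]
and multiplying over $k$ bounds $|\Pi|$.
\end{proof}

\begin{lemma} \label{lem:mono}
If $(u, v)$ and $(\tilde{u}, \tilde{v})$ are real and generic with $u \leq \tilde{u}$ and $v \geq \tilde{v}$, then $\NN(u, v)$ stochastically dominates $\NN(\tilde{u}, \tilde{v})$.
\end{lemma}
\begin{proof}
We couple the chains so that $\Lambda_k \geq \tilde{\Lambda}_k$ for all $k$. This holds for $k = N$; suppose that it holds for some $k \geq 1$. Letting $y \to -\infty$ shows that $r = n_k - \tilde{n}_k \geq 0$. With both lists sorted increasingly, the inequality also gives $u_i^k \leq \tilde{u}^k_{i + r}$ whenever $i + r \leq k$. We may therefore reorder $\tilde{u}^k$ so that $\tilde{u}^k - u^k$ has at most $r$ negative entries. Use the same Dirichlet vector for both chains. The two matrices in (\ref{eq:inertia}) then differ by
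\[
\diag(\tilde{u}^k - u^k) + (v_k - \tilde{v}_k) e e^T,
\]
which has at most $r$ negative eigenvalues. So the value of $n_-$ for the second chain exceeds that for the first by at most $r$, which means that $\Lambda_{k - 1} \geq \tilde{\Lambda}_{k - 1}$.
\end{proof}

\subsection{Complex data}

For $\phi \in \{0, \pi/2\}$, let $D_\phi$ be the set of data with $\Re\big(e^{-i\phi}(u_i - v_j)\big) > 0$ for all $i, j$.

\begin{lemma} \label{lem:complex}
The chain is well defined on $D_0 \cup D_{\pi/2}$, and the function
\[
G_s(u, v) = \EE \prod_{k = 1}^N p_k^s
\]
is holomorphic in $(u, v)$ on this set and entire in $s$. If data in $D_{\pi/2}$ converge to real generic data $(u, v)$, then for $\sigma \in \RR$ the values of $G_{i\sigma}$ stay bounded by $e^{N \pi |\sigma|}$ and converge to $\EE\big[|\Pi|^{i\sigma} e^{-\pi \sigma \NN}\big]$.
\end{lemma}
\begin{proof}
Let $(u, v) \in D_\phi$, and write $v' = (v_1, \ldots, v_{N - 1})$. For every $w$ in the closed simplex, the first pivot satisfies $\Re(e^{-i\phi} p) > 0$. The closed half-plane $\{\Re(e^{-i\phi} y) \geq \min_i \Re(e^{-i\phi} u_i)\}$, together with $\infty$, is mapped onto a disc by $y \mapsto (y - v_N)^{-1}$. By the Gauss-Lucas argument, the roots in (\ref{eq:mobius}) lie in the convex hull of the points $(u_l - v_N)^{-1}$, hence in this disc. So $u'$ lies in the same half-plane and $(u', v') \in D_\phi$. Thus the chain is well defined, and
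\begin{equation} \label{eq:rec}
G_s(u, v) = \EE\big[p^s\, G_s(u', v')\big].
\end{equation}
By induction, $G_s(u', v')$ is holomorphic and symmetric in $u'$, so it is holomorphic in the elementary symmetric functions of $u'$. By (\ref{eq:step}), these depend holomorphically on $(u, v_N)$ and continuously on $w$. Averaging over the compact simplex proves the first claim.

On $D_{\pi/2}$, we have $p \in \HH$, so $|p^{i\sigma}| \leq e^{\pi |\sigma|}$. As the data converge, for almost every $w$ the pair $(u', v')$ converges to real generic data, and $p^{i\sigma}$ converges to $|p|^{i\sigma}$ or $|p|^{i\sigma} e^{-\pi\sigma}$ according to the sign of the limiting pivot. The second claim follows from (\ref{eq:rec}) by induction and bounded convergence.
\end{proof}

\begin{prop} \label{prop:moments}
For real data with $\min u > \max v$ and for $s < -\theta(N - 1)$, we have $G_s(u, v) = K_s(u, v)$.
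\end{prop}
\begin{proof}
We induct on $N$, with both sides equal to $1$ for $N = 0$. After replacing $u$ by $u + t$, both sides are holomorphic in $\Re t > \max v - \min u$, so we may assume that $\min u$ is large. Both sides are invariant under a common translation of $u$ and $v$, so we may also assume that $v_N = 0$ and $\|v\| < \min u$.

Only partitions with $\ell(\lambda) \leq N - 1$ now contribute to (\ref{eq:series}). By (\ref{eq:mobius}) and Proposition \ref{prop:corner}, these satisfy
\[
\frac{C_\lambda(u^{-1})}{C_\lambda(1^N)} = \frac{\EE\, C_\lambda((u')^{-1})}{C_\lambda(1^{N - 1})}.
\]
Also $\min u' \geq \min u$, and setting $y = 0$ in (\ref{eq:step}) gives $\det u = p \det u'$. Substituting into (\ref{eq:series}), which converges absolutely by comparison with (\ref{eq:binom}), we obtain $K_s(u, v) = \EE[p^s K_s(u', v')]$. This is the recursion (\ref{eq:rec}).
\end{proof}

\subsection{Positivity of the eigenvalue laws}

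Recall $v(x)$ and $d$ from (\ref{eq:vd}). For fixed $a$, the data $(a, v(x))$ are generic for all but finitely many real $x$.

\begin{theorem} \label{thm:model}
Suppose that $M$ represents $a * b$. For all but countably many $x \in \RR$, the image of $M$ under
\[
c \mapsto \Big(\#\{i : c_i < x\},\ \prod_i |c_i - x|\Big)
\]
is the law of $(\NN, d|\Pi|)$ for the elimination chain with data $(a, v(x))$.
\end{theorem}
\begin{proof}
Consider the identity
\begin{equation} \label{eq:identity}
\int \det(c - z)^s dM(c) = d^s\, \EE\, G_s(a, v(z)).
\end{equation}
By Lemma \ref{lem:link} and Proposition \ref{prop:moments}, there is an $R$ such that it holds for real $z < -R$ and $s < -\theta(N - 1)$. For such $z$ both sides are entire in $s$, so it holds for all $s$. After increasing $R$, the data $(a, v(z))$ lie in $D_0$ for $\Re z < -R$, and they lie in $D_{\pi/2}$ for $\Im z < 0$. By Lemma \ref{lem:complex}, both sides are holomorphic on the union of these two half-planes. Hence (\ref{eq:identity}) holds for $\Im z < 0$.

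Take $x$ such that $|M|$ gives no mass to the hyperplanes $\{c_i = x\}$ and such that $(a, v(x))$ is almost surely generic. This excludes countably many $x$. Set $s = i\sigma$ and let $z \to x$ from below. By Lemma \ref{lem:complex} and bounded convergence,
\[
\int \prod_i |c_i - x|^{i\sigma}\, e^{-\pi \sigma \#\{i : c_i < x\}}\, dM(c) = \EE\big[(d|\Pi|)^{i\sigma} e^{-\pi\sigma\NN}\big] \qquad \text{for all } \sigma \in \RR.
\]
Let $\chi_j$ be the image of $M$, restricted to $\{\#\{i : c_i < x\} = j\}$, under $\sum_i \log|c_i - x|$, minus the law of $\log(d|\Pi|)$ restricted to $\{\NN = j\}$. The $\chi_j$ are finite real signed measures. Their supports are bounded above, because $M$ has compact support and $|\Pi|$ is bounded by Lemma \ref{lem:real}. The last display says that $\sum_j e^{-\pi\sigma j} \widehat{\chi}_j(\sigma) = 0$, so every $\chi_j$ vanishes by Lemma \ref{lem:unique}.
\end{proof}

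\begin{corr} \label{corr:order}
For real generic data, the law of $\NN(u, v)$ does not depend on the order of the entries of $v$.
\end{corr}
\begin{proof}
Let $\tilde{v}$ be a permutation of $v$. Since $K_s$ is symmetric, Proposition \ref{prop:moments} gives $G_s(u, v + z) = G_s(u, \tilde{v} + z)$ for very negative $z$ and $s$. Continue this identity as in the proof of Theorem \ref{thm:model}, let $z \to 0$ from below, and apply Lemma \ref{lem:unique}.
\end{proof}

\begin{theorem} \label{thm:pos}
For all $\beta > 0$, $N \geq 1$, and $a, b$, there are compactly supported probability measures $\rho_1^{a * b}, \ldots, \rho_N^{a * b}$ on $\RR$, weakly continuous in $a$ and stochastically increasing in each entry of $a$ and $b$, with the following property. If $a$ is deterministic or random and $M$ represents $a * b$, then the image of $M$ under $c \mapsto c_j$ is $\EE\, \rho_j^{a * b}$.
\end{theorem}
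\begin{proof}
Fix $a$ and $b$. The entries of $v(x)$ increase with $x$. By Lemma \ref{lem:mono}, the function $x \mapsto \PP(\NN(a, v(x)) \geq j)$ is nondecreasing on the set of generic $x$. If all poles lie on one side of $a$, then by (\ref{eq:mobius}) each $u^k$ stays in $[\min a, \max a]$ and all pivots have the same sign. The function is therefore $0$ for very negative $x$ and $1$ for large $x$. Hence there is a unique compactly supported probability measure $\rho_j^{a * b}$ with
\begin{equation} \label{eq:rho}
\rho_j^{a * b}\big((-\infty, x)\big) \leq \PP\big(\NN(a, v(x)) \geq j\big) \leq \rho_j^{a * b}\big((-\infty, x]\big) \qquad \text{for generic } x.
\end{equation}

Lemma \ref{lem:mono} also gives the monotonicity in $a$ and $b$; for the product, only $x > 0$ needs to be considered. The law of $\NN$ is unchanged when one increasing affine map is applied to all the data. So adding $\eps$ to $a$ translates $\rho_j^{a \bsum b}$ by $\eps$, and multiplying $a$ by $e^\eps$ dilates $\rho_j^{a \bprod b}$ by $e^\eps$. Together with monotonicity, this gives continuity in $a$ and locally uniform bounds on the support.

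On $\WW$, we have $c_j < x$ if and only if $\#\{i : c_i < x\} \geq j$. By Theorem \ref{thm:model} and (\ref{eq:rho}), we conclude that $M(c_j < x) = \EE\, \rho_j^{a * b}((-\infty, x))$ for all but countably many $x$.
\end{proof}

\begin{corr} \label{corr:dos}
For all deterministic $a, b$ and every polynomial $f$, we have
\[
\EE_{a * b}\Big[\sum_{i = 1}^N f(c_i)\Big] = \sum_{j = 1}^N \int f \, d\rho_j^{a * b}.
\]
In particular, the density of states of $a * b$ is a probability measure.
\end{corr}
\begin{proof}
Both sides are continuous and symmetric in $a$. By Lemma \ref{lem:smooth} and Theorem \ref{thm:pos}, they have the same average against every smooth density with compact support in the interior of $\WW$.
\end{proof}

\section{Fluctuations of the eigenvalues of a $\beta$-sum} \label{sec:fluct}

In this section, the empirical measures $\mu_N, \nu_N$ of $a, b$ converge weakly to $\mu, \nu$, at least one of which has more than two points in its support, and $E$ is a bulk point of $\mu \boxplus \nu$. The distribution functions of $\mu_N \boxplus \nu_N$ and $\mu \boxplus \nu$ are $F_N$ and $F$. We take $N$ large. Constants may depend on $\beta$, $\mu$, $\nu$, and $E$.

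\subsection{Definition of the adapted coordinate}

Suppose that $x \in \RR$ and $\omega_1, \omega_2 \in \HH$ solve
\begin{equation} \label{eq:sub}
m_\mu(\omega_1) = m_\nu(\omega_2) = (x - \omega_1 - \omega_2)^{-1},
\end{equation}
and call the common value $m \in \HH$. Define
\[
\alpha(y) = \frac{y - x + \omega_2}{y - \omega_1}, \qquad \gamma(y) = \frac{1}{\alpha(y)}.
\]
Then $\alpha(y) = 1 - \frac{1}{m(y - \omega_1)}$ and $\gamma(x - y) = 1 - \frac{1}{m(y - \omega_2)}$. The function $\alpha$ maps $\RR$ injectively into a circle surrounding $0$. Writing the equation of this circle, we find $\kappa > 0$ and $\zeta \in \CC$ such that on $\RR$
\begin{equation} \label{eq:circle}
|\alpha|^2 = \kappa + 2 \Re(\bar{\zeta} \alpha), \qquad \kappa |\gamma|^2 = 1 - 2\Re(\zeta\gamma).
\end{equation}
Integrate $\alpha(y)$ against $\mu$ and $\gamma(x - y)$ against $\nu$. Equations (\ref{eq:sub}) and (\ref{eq:circle}) give
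\begin{equation} \label{eq:center}
\int \alpha\, d\mu = \int \gamma\, d\nu = 0, \qquad \int |\alpha|^2 d\mu = \kappa, \qquad \int |\gamma|^2 d\nu = \kappa^{-1}.
\end{equation}
Hence $J = \int \alpha^2 d\mu \int \gamma^2 d\nu$ satisfies $|J| \leq 1$. Equality would force both $\alpha$ and $\gamma$ to take values in lines through $0$. Such a line meets a circle in at most two points, so our assumption gives $|J| < 1$.

\begin{lemma} \label{lem:sub}
There is an open interval $I \ni E$ such that for $x \in I$, the system (\ref{eq:sub}) for $\mu_N, \nu_N$ has a solution in a fixed compact subset of $\HH^2$ for which $|J|$ is bounded away from $1$. On $I$, the derivatives $F_N'$ converge uniformly to the positive continuous function $F'$, and
\begin{equation} \label{eq:FN}
-\pi N F_N(x) = \sum_{i = 1}^N \arg(a_i - \omega_1) + \sum_{k = 1}^N \big(\arg m + \arg(b_k - \omega_2)\big).
\end{equation}
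\end{lemma}
\begin{proof}
With $h_\mu(z) = -1/m_\mu(z) - z$, the system says that $\omega_2 = x + h_\mu(\omega_1)$ and that $\omega_1$ is a fixed point of $\omega \mapsto x + h_\nu(x + h_\mu(\omega))$. Since $h_\mu'(\omega_1) = \int \alpha^2 d\mu$ and $h_\nu'(\omega_2) = \int \gamma^2 d\nu$, the derivative of this map at $\omega_1$ is $J \neq 1$. By Rouch\'e's theorem, the system for $\mu_N, \nu_N$ has a solution which is holomorphic in $x$ on a fixed disc around $E$ and converges uniformly to the solution for $\mu, \nu$.

For $x \in \HH$, the fixed point is unique and is the subordination function, so $m$ is the Stieltjes transform of the free convolution \cite{BB}. This gives $F_N' = \Im m/\pi$ on $I$ and proves all claims except (\ref{eq:FN}). For $x \in \HH$, the function
\[
\int \log(y - \omega_1)\, d\mu_N(y) + \int \log(y - \omega_2)\, d\nu_N(y) + \log m
\]
has derivative $-m$ by (\ref{eq:sub}), and it is $\log(-x) + o(1)$ as $x \to i\infty$. It therefore equals $\int \log(y - x)\, d(\mu_N \boxplus \nu_N)(y)$. Taking imaginary parts as $x$ approaches $I$ gives (\ref{eq:FN}).
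\end{proof}

\subsection{The chain in the adapted coordinate}

Fix $x \in I$ such that $(a, x - b)$ is generic, and run the chain with these data. From now on, $\omega_1, \omega_2, m, \alpha, \gamma, \kappa$, and $J$ refer to $\mu_N, \nu_N$, and $x$. All estimates are uniform in $x$. The functions $\alpha$ and $\gamma$ are uniformly bounded on $\RR$.

Put $\gamma_k = \gamma(x - b_k)$ and $q = N^{-1} \sum_k \gamma_k^2$. By (\ref{eq:center}), Corollary \ref{corr:order}, and Lemma \ref{lem:steinitz}, we may order $b$ so that
\begin{equation} \label{eq:order}
\text{the partial sums of } \gamma_k, \quad \gamma_k^2 - q, \quad \text{and} \quad \kappa|\gamma_k|^2 - 1 \quad \text{are uniformly bounded.}
\end{equation}
With $w$ the Dirichlet vector of step $k$, define for $n \geq 0$
\[
t_n(k) = \frac{1}{k} \sum_{i = 1}^k \alpha(u_i^k)^n, \qquad \tau_n(k) = \sum_{i = 1}^k w_i\, \alpha(u_i^k)^n, \qquad \xi_n(k) = \tau_n(k) - t_n(k).
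\]
We use only $n \leq 3$, and we omit the argument when it is $k$. Note that $t_1(N) = 0$ and $q\, t_2(N) = J$. Conditional expectation given the steps before step $k$ is written $\EE_k$.

\begin{lemma} \label{lem:exact}
Let $g_n = \tau_n - \gamma_k \tau_{n + 1}$. For $k \geq 2$, we have $|t_n(k - 1) - t_n(k)| \leq C/k$ and
\begin{equation} \label{eq:exact}
(k - 1)\, t_1(k - 1) = k t_1 - \frac{g_1}{g_0}, \qquad (k - 1)\, t_2(k - 1) = k t_2 - \frac{2 g_2}{g_0} + \frac{g_1^2}{g_0^2}.
\end{equation}
Moreover, there is a constant $c > 0$ such that if $|\tau_1(k)| \leq c$ for all $k > K$, then
\begin{equation} \label{eq:count}
\pi\big(\NN - N F_N(x)\big) = -\sum_{k > K} \Im \log\big(1 - \gamma_k \tau_1(k)\big) + O(K).
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows by integration by parts, because $|\Lambda_{k - 1} - \Lambda_k| \leq 1$ and $\alpha^n$ has bounded variation on $\RR$. A direct computation gives
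\[
y_1 - y_2 = -m\, (y_1 - \omega_1)(y_2 - x + \omega_2)\big(1 - \alpha(y_1)\gamma(y_2)\big).
\]
Divide (\ref{eq:step}) by $\prod_l (u^k_l - y)$ and apply this formula to each difference. With $\eta = \gamma(y)$, we get
\[
\frac{\prod_i \big(1 - \alpha(u_i^{k - 1})\eta\big)}{\prod_i \big(1 - \alpha(u_i^k)\eta\big)} = \frac{1}{g_0} \sum_i w_i \frac{1 - \alpha(u_i^k)\gamma_k}{1 - \alpha(u_i^k)\eta} = \frac{1}{g_0}\sum_{n \geq 0} g_n \eta^n.
\]
The coefficients of $\eta$ and $\eta^2$ in the logarithm give (\ref{eq:exact}).

For $y \in \HH$, let $\Theta_k(y) = -\pi n_k + \sum_i \arg(u_i^k - y)$. This is a bounded harmonic function with boundary values $-\pi\Lambda_k$. By Lemma \ref{lem:real} and the maximum principle, $\Theta_{k - 1} - \Theta_k$ takes values in $(-\pi, \pi)$. By (\ref{eq:step}), its value at $\omega_1$ is therefore the principal argument of
\[
\sum_i w_i \frac{u_i^k - x + b_k}{u_i^k - \omega_1} = m\, (b_k - \omega_2)(1 - \gamma_k \tau_1).
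\]
Here $\arg(b_k - \omega_2) \in (-\pi, 0)$, and $\arg m$ stays in a compact subset of $(0, \pi)$. So for small $|\tau_1|$, the principal argument is the sum of the arguments of the three factors. Summing over $k$ and using $\Theta_0 = -\pi\NN$ and (\ref{eq:FN}) gives (\ref{eq:count}).
\end{proof}

The next lemma shows that $t_1$ stays close to $0$ until the last few steps. Its failure probability does not depend on $N$, which is what allows us to work at precision $\sqrt{\log N}$. Set $\delta = 1/10$ and $Y_k = t_2(k)/(k - 1)$.

\begin{lemma} \label{lem:stable}
For every $D > 0$ and $2 \leq K < N$, with probability at least $1 - C_D K^{-D}$, we have for all $K \leq k \leq N$
\[
|t_1(k)| \leq k^{3\delta - 1}, \qquad |Y_k| \leq \frac{C}{N} + k^{-3/2}, \qquad |\xi_n(k)| \leq k^{\delta - 1/2},
\]
and also $\sum_{k > K} |t_1(k - 1) - t_1(k)| \leq C$.
\end{lemma}
\begin{proof}
We may assume that $K$ is large. Suppose that $|t_1| \leq k^{3\delta - 1}$ and $|\xi_n| \leq k^{\delta - 1/2}$ at step $k$. Expanding (\ref{eq:exact}) in $t_1$ and the $\xi_n$ gives
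\begin{align}
t_1(k - 1) &= t_1 + \gamma_k Y_k + \gamma_k^2 t_1 Y_k + \frac{L_k}{k - 1} + O(k^{2\delta - 2}), \label{eq:t1}\\
Y_{k - 1} &= Y_k + \frac{2\gamma_k t_3 + \gamma_k^2 t_2^2 + L_k'}{(k - 1)(k - 2)} + O(k^{3\delta - 3}). \label{eq:Y}
\end{align}
Here $L_k$ and $L_k'$ are linear forms in $\xi_1, \xi_2, \xi_3$ whose coefficients are polynomials in $\gamma_k, t_2, t_3$. They are thus defined at every step, and they are martingale differences. By Lemma \ref{lem:dirichlet} and Burkholder's inequality, all moments of $\xi_n(k)$ and of the two sums below are of order $k^{-1/2}$, $k^{-1}$, and $k^{-2}$ respectively. By Markov's inequality and a union bound, with probability at least $1 - C_D K^{-D}$, we have for all $k \geq K$
\[
|\xi_n(k)| \leq k^{\delta - 1/2}, \qquad \Big|\sum_{l > k} \frac{L_l}{l - 1}\Big| \leq k^{\delta - 1}, \qquad \Big|\sum_{l > k} \frac{L_l'}{(l - 1)(l - 2)}\Big| \leq k^{\delta - 2}.
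\]
We work on this event. Define
\[
y_k = \frac{Y_N}{1 - q Y_N (N - k)}.
\]
Since $q Y_N = J/(N - 1)$ and $|J|$ is bounded away from $1$, we have $|y_k| \leq C/N$ and
\[
y_{k - 1} - y_k = q y_k y_{k - 1} = q y_k^2 + O(N^{-3}).
\]

We prove by downward induction that $|t_1(k)| \leq k^{3\delta - 1}$ and $|Y_k - y_k| \leq k^{-3/2}$. Both hold at $k = N$; assume them for all $l > k$. The $t_n$ are bounded and have increments $O(1/l)$. So (\ref{eq:order}) and summation by parts (Lemma \ref{lem:steinitz}) give
\[
\sum_{l > k} \gamma_l Y_l = O(k^{-1}), \qquad \sum_{l > k} \frac{2\gamma_l t_3(l) + (\gamma_l^2 - q) t_2(l)^2}{(l - 1)(l - 2)} = O(k^{-2}).
\]
Summing (\ref{eq:Y}), we obtain $Y_k = Y_N + q\sum_{l > k} Y_l^2 + O(k^{3\delta - 2})$. Subtract the corresponding equation for $y_k$ and use $\sum_{l > k} |Y_l - y_l|^2 \leq k^{-2}$ to get
\[
|Y_k - y_k| \leq \frac{C}{N} \sum_{l > k} |Y_l - y_l| + C k^{3\delta - 2}.
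\]
Summing (\ref{eq:t1}) gives
\[
|t_1(k)| \leq C \sum_{l > k} |Y_l|\, |t_1(l)| + C k^{2\delta - 1}, \qquad \text{where } \sum_{l > k} |Y_l| \leq C.
\]
The same two inequalities hold with $k$ replaced by any larger index. By Gronwall's inequality, $|Y_k - y_k| \leq C k^{3\delta - 2}$ and $|t_1(k)| \leq C k^{2\delta - 1}$. For large $K$, this closes the induction. Finally, (\ref{eq:t1}) bounds the increments of $t_1$ by $C(N^{-1} + k^{\delta - 3/2})$, which has bounded sum.
\end{proof}

\subsection{Rigidity and the central limit theorem}

\begin{prop} \label{prop:count}
Let $x \in I$ depend on $N$, with $(a, x - b)$ generic, and let $\NN = \NN(a, x - b)$. Then
\[
\pi\sqrt{\frac{\beta}{\log N}}\, \big(\NN - N F_N(x)\big)
\]
converges in law to a standard Gaussian. Moreover, $\PP(|\NN - N F_N(x)| > N^\eps) \leq N^{-D}$ for all $\eps, D > 0$ and large $N$.
\end{prop}
\begin{proof}
Let $K$ be large and work on the event of Lemma \ref{lem:stable}. For $k > K$,
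\[
-\log(1 - \gamma_k \tau_1) = \gamma_k \xi_1 + \gamma_k t_1 + \tfrac{1}{2}\gamma_k^2 \xi_1^2 + O(k^{4\delta - 3/2}),
\]
and the errors are summable. The sum of $\gamma_k t_1(k)$ is bounded by (\ref{eq:order}), summation by parts, and the last claim of Lemma \ref{lem:stable}. By Lemma \ref{lem:dirichlet} and (\ref{eq:circle}),
\[
\EE_k\, \xi_1^2 = \frac{t_2 - t_1^2}{k\theta + 1} = O(N^{-1} + k^{-3/2}), \qquad \EE_k |\xi_1|^2 = \frac{\kappa}{k\theta} + O(k^{-3/2}).
\]
Thus (\ref{eq:count}) becomes
\begin{equation} \label{eq:mart}
\pi\big(\NN - N F_N(x)\big) = \sum_{k > K} \Im(\gamma_k \xi_1) + \frac{1}{2}\sum_{k > K} \Im\big(\gamma_k^2 (\xi_1^2 - \EE_k\, \xi_1^2)\big) + O(K).
\end{equation}
Both sums are martingales. By Burkholder's inequality, for every $r \geq 2$ their $L^r$ norms are $O(\sqrt{\log N})$ and $O(1)$ respectively. Taking $K = \lceil N^{\eps/2} \rceil$ proves the tail bound.

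Now take $K = \lceil (\log N)^{1/4} \rceil$, so that the event of Lemma \ref{lem:stable} has probability tending to $1$. On this event, the conditional variances of the first martingale add up to
\[
\frac{1}{2}\sum_{k > K} \Big(|\gamma_k|^2\, \EE_k |\xi_1|^2 - \Re\big(\gamma_k^2\, \EE_k\, \xi_1^2\big)\Big) = \sum_{k > K} \frac{\kappa |\gamma_k|^2}{2\theta k} + O(1) = \frac{\log(N/K)}{\beta} + O(1),
\]
where we used (\ref{eq:order}) in the last step. The fourth moments of its increments have bounded sum. The martingale central limit theorem applies, and the other terms in (\ref{eq:mart}) are $o(\sqrt{\log N})$ in probability.
\end{proof}

\begin{theorem} \label{thm:clt}
Let $\beta > 0$, let $E$ be a bulk point, and let $j/N \to F(E)$. Define $x_j$ by $F_N(x_j) = j/N$, and let $X_j$ have law $\rho_j^{a \bsum b}$. Then
\[
\pi F'(E) N \sqrt{\frac{\beta}{\log N}}\, (X_j - x_j)
\]
converges in law to a standard Gaussian. Moreover, $\PP(|X_j - x_j| > N^{\eps - 1}) \leq N^{-D}$ for all $\eps, D > 0$ and large $N$.
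\end{theorem}
\begin{proof}
By Lemma \ref{lem:sub} and the weak continuity of free convolution, $x_j$ is well defined for large $N$ and tends to $E$. For $r \in \RR$, choose a generic point
\[
x = x_j + \frac{r + o(1)}{\pi F'(E) N}\sqrt{\frac{\log N}{\beta}}.
\]
Then $\pi(N F_N(x) - j) = (r + o(1))\sqrt{\beta^{-1}\log N}$. By Proposition \ref{prop:count}, $\PP(\NN \geq j)$ converges to the standard Gaussian distribution function at $r$. The first claim now follows from (\ref{eq:rho}). The second follows in the same way from the tail bound, applied with $\eps/2$ at generic points near $x_j \pm N^{\eps - 1}/2$, where we may assume $\eps < 1$.
\end{proof}

\begin{remark}
The counting function of $a \bprod b$ at $x$ and that of $a \bsum (-x b^{-1})$ at $0$ are given by the same chain. Proposition \ref{prop:count} therefore also applies to $\beta$-products, whenever the second pair satisfies its hypotheses.
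\end{remark}

\appendix

\section{Elementary lemmas} \label{sec:elem}

We record here the three facts from analysis and probability that were used above.

\begin{lemma} \label{lem:unique}
Let $\chi_0, \ldots, \chi_N$ be finite real signed measures on $\RR$ whose supports are bounded above, and let $\widehat{\chi}_j(\sigma) = \int e^{i\sigma r} d\chi_j(r)$. If $\sum_j e^{-\pi\sigma j} \widehat{\chi}_j(\sigma) = 0$ for all $\sigma \in \RR$, then all $\chi_j$ vanish.
\end{lemma}
\begin{proof}
Otherwise, let $j$ be the least index with $\chi_j \neq 0$. The hypothesis gives $|\widehat{\chi}_j(\sigma)| \leq C e^{-\pi\sigma}$ for $\sigma \geq 0$. Since $\chi_j$ is real, $|\widehat{\chi}_j(\sigma)| \leq C e^{-\pi|\sigma|}$ for all $\sigma$. So $\chi_j$ has a real analytic density. This density vanishes on a half-line, hence everywhere, which is a contradiction.
\end{proof}

\begin{lemma} \label{lem:dirichlet}
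Let $z_1, \ldots, z_k \in \CC$ have mean $t$, let $w$ be a Dirichlet vector, and let $\xi = \sum_i w_i z_i - t$. Then $\EE\, \xi = 0$,
\[
\EE\, \xi^2 = \frac{k^{-1}\sum_i z_i^2 - t^2}{k\theta + 1}, \qquad \EE |\xi|^2 = \frac{k^{-1}\sum_i |z_i|^2 - |t|^2}{k\theta + 1},
\]
and the $L^r$ norm of $\xi$ is at most $C_r \|z\| k^{-1/2}$ for every $r \geq 2$.
\end{lemma}
\begin{proof}
Write $w_i = \Gamma_i/S$, where the $\Gamma_i$ are independent Gamma variables of shape $\theta$ and $S$ is their sum. Then $S$ is independent of $w$, and $S\xi = \sum_i (\Gamma_i - \theta)(z_i - t)$. The identities follow from $\EE S^2 = k\theta(k\theta + 1)$. The bound follows from the Marcinkiewicz-Zygmund inequality, since the $L^r$ norm of $S$ is at least $k\theta$.
\end{proof}

\begin{lemma} \label{lem:steinitz}
Vectors in $\RR^n$ of norm at most $1$ with sum zero can be ordered so that all partial sums have norm at most $n$. If complex numbers $e_1, \ldots, e_N$ have partial sums bounded by $A$, then for any $Z_k, \ldots, Z_N$,
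\[
\Big|\sum_{l = k}^N e_l Z_l\Big| \leq 2A\Big(|Z_k| + \sum_{l > k} |Z_l - Z_{l - 1}|\Big).
\]
\end{lemma}
\begin{proof}
The first statement is the Steinitz lemma, with the constant of \cite{GS}. For the second, write $Z_l$ as $Z_k$ plus its increments and exchange the order of summation.
\end{proof}

\begin{thebibliography}{BHNY}

\bibitem[BB]{BB} S. Belinschi and H. Bercovici. A new approach to subordination results in free probability. \textit{J. Anal. Math.} 101, 2007.

\bibitem[BCG]{BCG} F. Benaych-Georges, C. Cuenca, and V. Gorin. Matrix addition and the Dunkl transform at high temperature. \textit{Comm. Math. Phys.} 394, 2022.

\bibitem[BES1]{BES1} Z. Bao, L. Erd\H{o}s, and K. Schnelli. Local law of addition of random matrices on optimal scale. \textit{Comm. Math. Phys.} 349, 2017.

\bibitem[BES2]{BES2} Z. Bao, L. Erd\H{o}s, and K. Schnelli. Convergence rate for spectral distribution of addition of random matrices. \textit{Adv. Math.} 319, 2017.

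\bibitem[BF]{BF} T. Baker and P. Forrester. Nonsymmetric Jack polynomials and integral kernels. \textit{Duke Math. J.} 95, 1998.

\bibitem[BG]{BG} A. Borodin and V. Gorin. General $\beta$-Jacobi corners process and the Gaussian free field. \textit{Comm. Pure Appl. Math.} 68, 2015.

\bibitem[BHNY]{BHNY} P. Bourgade, C. Hughes, A. Nikeghbali, and M. Yor. The characteristic polynomial of a random unitary matrix: a probabilistic approach. \textit{Duke Math. J.} 145, 2008.

\bibitem[BMP]{BMP} P. Bourgade, K. Mody, and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \textit{Comm. Math. Phys.} 390, 2022.

\bibitem[BR]{BR} D. Brennecken and M. R\"osler. The Dunkl-Laplace transform and Macdonald's hypergeometric series. \textit{Trans. Amer. Math. Soc.} 376, 2023.

\bibitem[BSX]{BSX} Z. Bao, K. Schnelli, and Y. Xu. Central limit theorem for mesoscopic eigenvalue statistics of the free sum of matrices. arXiv:2001.07661.

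\bibitem[CL]{CL} Z. Che and B. Landon. Local spectral statistics of the addition of random matrices. arXiv:1701.00513.

\bibitem[dJ]{dJ} M. de Jeu. Paley-Wiener theorems for the Dunkl transform. \textit{Trans. Amer. Math. Soc.} 358, 2006.

\bibitem[For]{For} P. Forrester. \textit{Log-gases and random matrices}. Princeton University Press, 2010.

\bibitem[FR]{FR} P. Forrester and E. Rains. Interpretations of some parameter dependent generalizations of classical matrix ensembles. \textit{Probab. Theory Related Fields} 131, 2005.

\bibitem[GM]{GM} V. Gorin and A. Marcus. Crystallization of random matrix orbits. \textit{Int. Math. Res. Not.}, 2020. arXiv:1706.07393.

\bibitem[GS]{GS} V. Grinberg and S. Sevast'yanov. Value of the Steinitz constant. \textit{Funct. Anal. Appl.} 14, 1980.

\bibitem[Gus]{Gus} J. Gustavsson. Gaussian fluctuations of eigenvalues in the GUE. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} 41, 2005.

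\bibitem[HL]{HL} J. Huang and B. Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. \textit{Probab. Theory Related Fields} 175, 2019.

\bibitem[KX]{KX} D. Keating and J. Xu. Edge universality of $\beta$-additions through Dunkl operators. Preprint, 2024.

\bibitem[Mic]{Mic} R. Mickler. Hidden structure of Jack Littlewood-Richardson coefficients. arXiv:2605.10608.

\bibitem[MSS]{MSS} A. Marcus, D. Spielman, and N. Srivastava. Finite free convolutions of polynomials. \textit{Probab. Theory Related Fields} 182, 2022.

\bibitem[OO]{OO} A. Okounkov and G. Olshanski. Shifted Jack polynomials, binomial formula, and applications. \textit{Math. Res. Lett.} 4, 1997.

\bibitem[Opd]{Opd} E. Opdam. Harmonic analysis for certain representations of graded Hecke algebras. \textit{Acta Math.} 175, 1995.

\bibitem[PX]{PX} L. Petrov and J. Xu. Perturbed beta corners process. arXiv:2607.27810.

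\bibitem[Rai]{Rai} E. Rains. Multivariate quadratic transformations and the interpolation kernel. \textit{SIGMA} 14, 2018.

\bibitem[Ros]{Ros} M. R\"osler. A positive radial product formula for the Dunkl kernel. \textit{Trans. Amer. Math. Soc.} 355, 2003.

\bibitem[RS]{RS} Q. Rahman and G. Schmeisser. \textit{Analytic theory of polynomials}. Oxford University Press, 2002.

\bibitem[RV]{RV} M. R\"osler and M. Voit. Positivity of Dunkl's intertwining operator via the trigonometric setting. \textit{Int. Math. Res. Not.}, 2004. arXiv:math/0405368.

\bibitem[Sta]{Sta} R. Stanley. Some combinatorial properties of Jack symmetric functions. \textit{Adv. Math.} 77, 1989.

\bibitem[Sun]{Sun} Y. Sun. Matrix models for multilevel Heckman-Opdam and multivariate Bessel measures. arXiv preprint, September 2016.

\end{thebibliography}

\end{document}
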